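\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}

\newcommand{\R}{\mathbb R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Cc}{C_{\mathrm c}^\infty}
\newcommand{\Cb}{C_{\mathrm b}^\infty}
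\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Maximal hypoellipticity for pseudodifferential systems]{Maximal hypoellipticity for polynomials in pseudodifferential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the maximal estimates satisfied by noncommutative polynomials in first order pseudodifferential operators with imaginary principal symbols. The criterion is injectivity in a cone of representations of a nilpotent group. This proves the pseudodifferential form of the Helffer--Nourrigat conjecture, formulated by Nourrigat in 1986. H\"ormander's bracket condition is replaced by finite generation, so the theorem also applies along any singular foliation and to any system with real analytic symbols. It is deduced from a lower bound of Melin type, which transfers inequalities from the representations to the manifold with an arbitrarily small loss in the constant.
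\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article determines when a polynomial in first order pseudodifferential operators controls all monomials of the same degree. Let $X_1,\dots,X_p$ be such operators, with principal symbols $iq_1,\dots,iq_p$, where the $q_j$ are real. We assume only that the iterated Poisson brackets of the $q_j$ generate a finitely generated ideal near a given covector $\rho_0$. This covers:
\begin{itemize}
\item pseudodifferential operators satisfying the microlocal bracket condition, as in \cite{BCN,Nou86},
\item vector fields which generate a singular foliation in the sense of \cite{AS09}, whatever the dimensions of the leaves,
\item arbitrary operators with real analytic principal symbols.
\end{itemize}

To these data one attaches a nilpotent Lie algebra $\fg$ and a cone $\Gamma\subseteq\fg^*$. An operator $P=\sum_{|\alpha|\le m}A_\alpha X^\alpha$ with coefficients of order zero has a principal part $P_{\rho_0}$ in the enveloping algebra of $\fg$. Our main result, Theorem \ref{thm:main}, says that
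\[
 \sum_{|\alpha|\le m}\|BX^\alpha u\|\le C\big(\|Pu\|+\|u\|\big)
\]
holds for some $B$ of order zero, elliptic at $\rho_0$, if and only if $P_{\rho_0}$ is injective in the Kirillov representation $\pi_\ell$ for every nonzero $\ell\in\Gamma$. The $X_j$ may carry weights, and $P$ may be overdetermined. Under the bracket condition we deduce microlocal hypoellipticity.

The question goes back to H\"ormander's theorem on sums of squares \cite{Hor67}, and to its treatment by nilpotent groups in the work of Rothschild and Stein \cite{RS}. After proving Rockland's conjecture \cite{HN79}, Helffer and Nourrigat proposed the criterion above for vector fields satisfying the bracket condition. They proved its necessity, and its sufficiency in many cases \cite{HN85}. The local conjecture was settled by Androulidakis, Mohsen and Yuncken \cite{AMY22}, and the microlocal one by Mohsen \cite{Moh26a,Moh26b}; see \cite{Deb} for a survey. Both proofs construct a pseudodifferential calculus from a groupoid. They build on the convolution algebras of singular foliations \cite{AS09,AS11,AMY21} and on the use of dilations in \cite{DS,vEY}.

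Microlocal problems are invariant under canonical transformations, but the class of vector fields is not. Nourrigat \cite{Nou86} therefore formulated the conjecture for pseudodifferential $X_j$, and proved that the criterion is necessary. He later obtained the converse for a class of first order systems \cite{Nou90,Nou91}, extending the theorem of Egorov and H\"ormander on subelliptic operators \cite[Chapter 27]{Hor85}. To our knowledge, sufficiency for general $P$ has remained open. In \cite{Moh26b} the coefficients $A_\alpha$ are pseudodifferential, but the $X_j$ are vector fields. This matters for the method, since the groupoid is made from the flows of the $X_j$ on the manifold, whereas in general $e^{X_j}$ is a Fourier integral operator. We shall prove estimates directly, and we construct neither a calculus nor a parametrix.

\medskip

To see what replaces the groupoid, take first $X_j=\partial_j$ on $\R^n$. The operators
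\[
 U_t(f)=\int f(Y)\,e^{t(Y_1X_1+\dots+Y_nX_n)}\,dY
\]
are the Fourier multipliers of Littlewood--Paley theory, and the norm of $U_t(f)$ is the supremum of $|\hat f|$. For a general system we integrate over $\fg$ in the same way. When the $X_j$ are vector fields, the result is a smooth kernel on a path-holonomy bisubmersion, as in \cite{AS09,AMY21}. The formula still makes sense for pseudodifferential operators, and as $t\to0$ it yields representations of the group of $\fg$. Two problems remain.

The first is to identify these representations. For vector fields one examines the stabilizer of a point, and takes limits of stabilizers in a Grassmannian \cite{Moh21}. We replace the point by a wave packet \cite{CF,CR,Tat}. On a wave packet, $tX_j$ acts through the first order Taylor polynomial of its symbol, with an error $O(t)$ at every frequency. A wave packet thus has an approximate stabilizer in the product of the nilpotent group with a Heisenberg group. Together with a polynomial growth argument in the style of Hulanicki \cite{Hul}, this shows that the limit representations are exactly those of $\Gamma$. No normal form for the $q_j$ is needed.

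The second problem is to pass from one scale $t$ to all scales. The commutator of $X^\alpha$ with $U_t(f)$ has the same order as $X^\alpha$. It becomes small, however, after averaging over a long interval of $\log t$. This allows a localization in the scale variable, modelled on the IMS formula for Schr\"odinger operators.

\medskip

Section \ref{sec:systems} contains the definitions, the main statements and the results from representation theory that we use. The operators $U_t(f)$ are introduced in Section \ref{sec:averages}. We identify their limits in Section \ref{sec:limits} and sum over the scales in Section \ref{sec:scales}. These three sections work at a fixed frequency $1/h$, uniformly in $h$. The frequencies are reassembled in Section \ref{sec:proofs}.

\section{Finitely generated systems and their cones}\label{sec:systems}

Let $M$ be a closed $n$-manifold with a smooth positive density, and fix $\rho_0\in T^*M\setminus0$. Compactness is only a convenience, as our statements are microlocal. We write $\Psi^k(M)$ for the classical pseudodifferential operators of order $k$, and $\|\cdot\|$ for the $L^2$ norm.

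\subsection{Systems}

We use the following notation throughout.
\begin{enumerate}
\item A \emph{system} consists of operators $X_1,\dots,X_p\in\Psi^1(M)$ with principal symbols $iq_j$, where $q_j$ is real, together with positive integer weights $w_1,\dots,w_p$.
\item For a word $\alpha=(\alpha_1,\dots,\alpha_k)$ we put $X^\alpha=X_{\alpha_1}\cdots X_{\alpha_k}$ and $|\alpha|=w_{\alpha_1}+\dots+w_{\alpha_k}$. We fix a positive common multiple $m$ of the weights, and write $\bX$ for the tuple $(X^\alpha)_{|\alpha|=m}$.
\item Let $\ff$ be the free real Lie algebra on $Y_1,\dots,Y_p$, graded so that $Y_j$ has weight $w_j$. Its dilations are denoted $\delta_t$. We define $Y^\alpha$ and $\bY$ in the enveloping algebra as above.
\item Let $Y\mapsto q_Y$ be the Lie algebra homomorphism on $\ff$ which sends $Y_j$ to $q_j$, for the bracket $\{a,b\}=H_ab=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$.
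\end{enumerate}

\begin{definition}\label{def:fg}
The system is \emph{finitely generated at $\rho_0$} if there are an integer $r\ge1$ and a neighbourhood of $\rho_0$ on which every $q_Y$ is a linear combination, with smooth coefficients, of the $q_Z$ with $Z\in\ff_{\le r}$.
\end{definition}

\begin{exs}
\begin{enumerate}
\item The \emph{bracket condition of order $r$} asks that $q_Z(\rho_0)\ne0$ for some $Z$ of weight $r$. It implies finite generation.
\item Vector fields whose iterated brackets generate a singular foliation form a system which is finitely generated everywhere.
\item Suppose the $q_j$ are real analytic. The ring of analytic germs at $\rho_0$ is Noetherian, so the ideal of all the $q_Y$ is generated in weights $\le r$ for some $r\ge\max w_j$. The finitely many relations which express $\{q_j,q_Z\}$, for $Z$ in a basis of $\ff_{\le r}$, hold on a common neighbourhood. By induction on the weight, the system is finitely generated.
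\item In coordinates $(x,y,s;\xi,\eta,\sigma)$, consider the symbols $x^2\eta$, $\xi^2/\eta$, $\sigma$, $s^k\eta$ near $\rho_0=(0,0,0;0,1,0)$. They satisfy the bracket condition. The first two Hamiltonian fields vanish at $\rho_0$, and their linearizations preserve no common Lagrangian subspace. Hence no canonical transformation turns these symbols into those of vector fields.
\end{enumerate}
\end{exs}

From now on the system is finitely generated at $\rho_0$.

\begin{definition}[cf.\ \cite{HN85,Nou86}]
The \emph{cone} $\Gamma$ at $\rho_0$ is the set of linear forms on $\ff$ of the form
\[
 \ell(Y)=\lim_{\nu\to\infty}h_\nu^{-1}\,q_{\delta_{t_\nu}Y}(z_\nu),
 \qquad t_\nu\to0^+,\quad h_\nu\to0^+,\quad z_\nu\to\rho_0 .
\]
\end{definition}

If the limit exists on $\ff_{\le r}$, then it exists and vanishes on $\ff_{>r}$. We may therefore regard $\Gamma$ as a subset of $\fg^*$, where $\fg=\ff/\ff_{>R}$ for any $R\ge r$. The choice of $R$ does not affect the statements below. It will be useful to take
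\[
 R=r+m .
\]
Let $G$ be the simply connected group of $\fg$, identified with $\fg$ by the exponential map. We write $\pi_\ell$ for the irreducible unitary representation attached to $\ell\in\fg^*$ by Kirillov's construction with the character $e^{i\ell}$. The set $\Gamma$ is closed and invariant under dilations. It is also invariant under the coadjoint action, see Remark \ref{rmk:invariance}.

\subsection{The main results}

Consider an operator
\[
 P=\sum_{|\alpha|\le m}A_\alpha X^\alpha ,
\]
where each $A_\alpha$ is a column of elements of $\Psi^0(M)$, of a fixed height. If $a_\alpha$ is the principal symbol of $A_\alpha$, we put $P_{\rho_0}=\sum_{|\alpha|=m}a_\alpha(\rho_0)Y^\alpha$.

\begin{thm}\label{thm:main}
For a system which is finitely generated at $\rho_0$, the following are equivalent.
\begin{enumerate}
\item For every $\ell\in\Gamma\setminus\{0\}$, the operator $\pi_\ell(P_{\rho_0})$ is injective on smooth vectors.
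\item There are $B\in\Psi^0(M)$, elliptic at $\rho_0$, and $C>0$ such that
\[
 \sum_{|\alpha|\le m}\|BX^\alpha u\|\le C\big(\|Pu\|+\|u\|\big),\qquad u\in C^\infty(M).
\]
\item Statement (b) holds with $\|u\|$ replaced by $\sum_{|\alpha|<m}\|X^\alpha u\|$.
\end{enumerate}
\end{thm}

If (b) holds at every point of $T^*M\setminus0$, then a finite covering shows that it holds with $B=1$.

\begin{cor}\label{cor:regularity}
Assume the bracket condition of order $r$ at $\rho_0$, and condition (a) of Theorem \ref{thm:main}. Then $\rho_0$ has a conic neighbourhood $V$ with the following property. If $u$ is a distribution and $Pu$ is microlocally in $H^s$ at $\rho\in V$, then $X^\alpha u$ is microlocally in $H^{s+(m-|\alpha|)/r}$ at $\rho$, for all $|\alpha|\le m$. In particular $\WF(u)\cap V=\WF(Pu)\cap V$.
\end{cor}

Both results come from a lower bound in the spirit of Melin's inequality \cite{Mel}. Fix a Hermitian matrix $(Q_{\alpha\beta})$ indexed by the words of weight $m$. For a tuple $v=(v_\alpha)$ of vectors in any Hilbert space, put $Q(v)=\sum Q_{\alpha\beta}\langle v_\beta,v_\alpha\rangle$.

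\begin{thm}\label{thm:melin}
For a system which is finitely generated at $\rho_0$, the following are equivalent.
\begin{enumerate}
\item $Q(\pi_\ell(\bY)v)\ge0$ for every $\ell\in\Gamma$ and every smooth vector $v$ of $\pi_\ell$.
\item For every $\eps>0$ there is a conic neighbourhood $V$ of $\rho_0$ such that every $B\in\Psi^0(M)$ with $\WF(B)\subset V$ satisfies, for some $C$,
\[
 Q(\bX Bu)\ge-\eps\|\bX Bu\|^2-C\|u\|^2,\qquad u\in C^\infty(M).
\]
\end{enumerate}
\end{thm}

\begin{exs}
\begin{enumerate}
\item Let $P=X_1^2+\dots+X_{p-1}^2+X_p$, with weights $(1,\dots,1,2)$ and $m=2$. If $\pi_\ell(P_{\rho_0})v=0$, then pairing with $v$ and taking real parts shows that all the $\pi_\ell(Y_j)$ annihilate $v$. So condition (a) of Theorem \ref{thm:main} always holds. The Rothschild--Stein $L^2$ estimate is therefore valid for every finitely generated system.
\item Finite generation cannot be omitted. On the two-torus take $X_1=\partial_x$ and $X_2=a(x)\partial_y$, where the zero set of $a$ is a closed arc $I$ of positive length, and let $P=X_1^2+X_2^2$. Solve $(1-\partial_x^2+k^2a^2)f_k=1$. As $k\to\infty$, the $f_k$ converge weakly in $H^1$ to the solution of the Dirichlet problem on $I$, extended by zero. This limit is not in $H^2$. So the functions $f_k(x)e^{iky}$ violate $\|X_1^2u\|\le C(\|Pu\|+\|u\|)$.
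\end{enumerate}
\end{exs}

\subsection{Two results from representation theory}

The first result is due to Helffer and Nourrigat \cite{HN85,Nou87}. A proof for all homogeneous groups is given by Hebisch \cite{Heb}. We write $\cU(\fg)$ for the complex enveloping algebra.

\begin{thm}\label{thm:rockland}
Let $\Gamma\subseteq\fg^*$ be closed and invariant under dilations and the coadjoint action. Let $E,E'\in\cU(\fg)$ be homogeneous of the same positive degree. Suppose $\pi_\ell(E)$ is injective on smooth vectors for all $\ell\in\Gamma\setminus\{0\}$. Then there is $C$ such that $\|\pi_\ell(E')v\|\le C\|\pi_\ell(E)v\|$ for all $\ell\in\Gamma$ and all smooth vectors $v$.
\end{thm}

\begin{remark}\label{rmk:columns}
We need this for a column $E$ of degree $m$, with $E'=\bY$. Note first that $\pi_\ell(\bY)$ is injective for $\ell\ne0$. Indeed $\pi_\ell(Y_j)^{m/w_j}v=0$ implies $\pi_\ell(Y_j)v=0$ by skew-symmetry, and the $Y_j$ generate $\fg$. So the theorem applies to $E_s=(1-s)\bY^*\bY+sE^*E$ for $0\le s\le1$, and gives
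\[
 \|\pi_\ell(E_0)v\|+\|\pi_\ell(E_1)v\|\le C\|\pi_\ell(E_s)v\| .
\]
This estimate is stable under small changes of $s$, so $C$ can be chosen independent of $s$. Since $E_0$ is a symmetric Rockland operator, $\pi_\ell(E_0)$ is essentially self-adjoint on smooth vectors \cite[Proposition 4.1.15]{FR}. Finitely many applications of the Kato--Rellich theorem give the same for $\pi_\ell(E_1)$. Monotonicity of the operator square root now yields $\|\pi_\ell(\bY)v\|^2\le C\|\pi_\ell(E)v\|^2$.
\end{remark}

For the second result, let $N$ be a simply connected nilpotent group and $S=\exp\fs$ a connected subgroup. Let $\chi=e^{i\mu}$ be a character of $S$, where $\mu\in\fs^*$ vanishes on $[\fs,\fs]$. The representation $\Ind_S^N\chi$ acts by left translations on a Hilbert space in which the functions
\begin{equation}\label{eq:sharp}
 f^\sharp(x)=\int_Sf(xy)\chi(y)\,dy,\qquad f\in\Cc(N),
\end{equation}
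are dense. Their norms are given by $\int_{N/S}|f^\sharp|^2=\int_S(f^**f)\chi$. The direct integral decomposition of this representation \cite{CGG} and the continuity of the Kirillov map give, for every finite measure $F$ on $N$,
\begin{equation}\label{eq:induced}
 \|(\Ind_S^N\chi)(F)\|=\sup\{\|\pi_\lambda(F)\| : \lambda|_\fs=\mu\}.
\end{equation}

\section{Averages of the flows}\label{sec:averages}

\subsection{The semiclassical system}

Choose coordinates in which the density is Lebesgue measure, and regard $\rho_0$ as a point $z_0\in\R^{2n}$.

\begin{lemma}\label{lem:cutoff}
There are real functions $\tilde q_j\in\Cc(\R^{2n})$, equal to $q_j$ near $z_0$, which satisfy Definition \ref{def:fg} on all of $\R^{2n}$, with the same $r$ and with compactly supported coefficients.
\end{lemma}

\begin{proof}
Let $\chi$ be a real cutoff, equal to $1$ near $z_0$ and supported in the neighbourhood of Definition \ref{def:fg}. Put $\tilde q_j=\chi^{w_j}q_j$. Let $I_k\subseteq C^\infty(\R^{2n})$ be the ideal generated by the functions $\chi^wq_Y$, with $Y$ of weight $w\le k$. Then $I_k=I_r$ for $k\ge r$. For $Y,Z$ of weights $w,w'$, the Leibniz rule gives
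\[
 \{\chi^wq_Y,\chi^{w'}q_Z\}-\chi^{w+w'}q_{[Y,Z]}\in I_w+I_{w'}\subseteq I_{w+w'-1}.
\]
Hence $\{I_k,I_l\}\subseteq I_{k+l}$, and by induction $\tilde q_Y-\chi^wq_Y\in I_{w-1}$. So the $\tilde q_Y$ of weight at most $k$ generate $I_k$. The coefficients can be cut off outside a neighbourhood of $\supp\chi$.
\end{proof}

This modification does not change $\Gamma$. Until the end of Section \ref{sec:scales} we write $q_j$ for $\tilde q_j$, and the letter $X$ refers to the semiclassical operators defined below. All estimates are uniform in $h\in(0,1]$. Our reference for the semiclassical calculus is \cite{Zwo}.

\begin{enumerate}
\item We write $\Op_h$ for the semiclassical Weyl quantization, and $a^w=\Op_1(a)$. Let $\Psi_h$ be the algebra of families $\Op_h(a_h)$ with $a_h$ bounded in $\Cb(\R^{2n})$. A \emph{coefficient} is a function $Y\mapsto C(Y)\in\Psi_h$, possibly depending on $t\in(0,1]$, whose symbol and all its $Y$-derivatives are bounded in $\Cb$, uniformly in $t,h$ and locally uniformly in $Y$. We use the same word for the symbols.

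\item Put $X_j=\frac ih\Op_h(q_j)$, and extend $Y_j\mapsto X_j$ to a Lie algebra homomorphism $Y\mapsto X_Y$ on $\ff$. For each $h$ these operators are bounded and skew-adjoint, and $X_Y=\frac ih\Op_h(q_Y+O(h^2))$. We have $[X_Y,\Psi_h]\subseteq\Psi_h$.

\item We identify $\fg$ with $\ff_{\le R}$ as a vector space, and complete the generators to a homogeneous basis $Y_1,\dots,Y_d$ of weights $w_1,\dots,w_d$. We abbreviate $X_a=X_{Y_a}$ and $q_a=q_{Y_a}$.

\item For $Y\in\fg$ let $U(Y)=e^{X_Y}$, and let $\kappa_Y$ be the time one flow of $-H_{q_Y}$. By Egorov's theorem, conjugation by $U(Y)$ preserves coefficients, and for $a\in\Cb$,
\[
 U(Y)\Op_h(a)U(-Y)=\Op_h(a\circ\kappa_Y^{-1})+hC(Y)
\]
with $C$ a coefficient. The $Y$-derivatives are controlled by Duhamel's formula. Modulo $O(h^\infty)$, the symbol of the left side is supported in $\kappa_Y(\supp a)$.

\item We write $X^t_Y$, $q^t_Y$, $\kappa^t_Y$ and $U_t(Y)$ for the objects attached to $\delta_tY$. Thus $X_a^t=t^{w_a}X_a$.
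\end{enumerate}

The next lemma is the analogue of the invariance of a singular foliation under its own flows \cite{AS09}. We denote by $Z^r$ the right invariant vector field on $G$ defined by $Z\in\fg$.

\begin{lemma}\label{lem:conjugation}
For $Z\in\fg$ there are coefficients, different on each line, such that
\begin{align}
 q^t_Z\circ(\kappa^t_Y)^{-1}&=q^t_{\Ad_YZ}+t^{m+1}\textstyle\sum_ac_a(Y)q^t_a,\label{eq:classical}\\
 U_t(Y)X^t_ZU_t(-Y)&=X^t_{\Ad_YZ}+t^{m+1}\big(\textstyle\sum_aC_a(Y)X^t_a+C_0(Y)\big),\label{eq:quantum}\\
 Z^rU_t(Y)&=\Big(X^t_Z+t^{m+1}\big(\textstyle\sum_aC_a(Y)X^t_a+C_0(Y)\big)\Big)U_t(Y),\label{eq:dU}\\
 Z^r(\kappa^t_Yz)&=-H_k(\kappa^t_Yz),\qquad k=q^t_Z+t^{m+1}\textstyle\sum_ac_a(Y)q^t_a.\label{eq:dkappa}
\end{align}
In the last two lines, $Z^r$ acts in the variable $Y$.
\end{lemma}

\begin{proof}
By finite generation, the functions $q_a\circ\exp(sH_{q_Y})$ with $w_a\le r$ solve a linear differential system in $s$, whose matrix is bounded in $\Cb$. So for any $W\in\ff$ we have $q_W\circ\kappa_Y^{-1}=\sum_{w_a\le r}c_a(Y)q_a$. Egorov's theorem and the product formula then give
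\begin{equation}\label{eq:module}
 U(Y)X_WU(-Y)=\sum_{w_a\le r}C_a(Y)X_a+C_0(Y).
\end{equation}
Taylor's formula, with brackets computed in $\ff$, expresses the left side of \eqref{eq:quantum} as
\[
 \sum_{k<R}\frac1{k!}X^t_{\ad_Y^kZ}+\int_0^1\frac{(1-s)^{R-1}}{(R-1)!}\,U_t(sY)X^t_{\ad_Y^RZ}U_t(-sY)\,ds .
\]
The components of weight at most $R$ add up to $X^t_{\Ad_YZ}$. Every other component carries a factor $t^{R+1}=t^{m+1}t^r$, so by \eqref{eq:module} it has the form of the remainder. This proves \eqref{eq:quantum}, and \eqref{eq:classical} is proved in the same way.

Let $W\in\fg$ be the value of $Z^r$ at $Y$, so that $\int_0^1\Ad_{sY}W\,ds=Z$. The derivatives of $U_t(Y)$ and $\kappa_Y^tz$ in the direction $W$ are
\[
 \Big(\int_0^1U_t(sY)X^t_WU_t(-sY)\,ds\Big)U_t(Y)
 \qquad\text{and}\qquad -H_k(\kappa^t_Yz),
\]
where $k=\int_0^1q^t_W\circ(\kappa^t_{sY})^{-1}ds$. This gives \eqref{eq:dU} and \eqref{eq:dkappa}.
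\end{proof}

\begin{remark}\label{rmk:invariance}
If $(t_\nu,h_\nu,z_\nu)$ defines $\ell\in\Gamma$, then by \eqref{eq:classical} the points $(\kappa_Y^{t_\nu})^{-1}z_\nu$ define $\ell\circ\Ad_Y$. So $\Gamma$ is a union of coadjoint orbits.
\end{remark}

\subsection{Convolution}

We view $\cU(\fg)$ as the convolution algebra of distributions supported at the identity of $G$. Thus $Z*f=-Z^rf$ for $Z\in\fg$.

\begin{definition}
For $f\in\Cc(G)$ we put
\[
 U_t(f)=\int_\fg f(Y)U_t(Y)\,dY .
\]
We write $\cK$ for the space of families $\int C(Y)U_t(Y)\,dY$, defined for small $t$, where $C$ is a coefficient supported in a fixed compact subset of $\fg$.
\end{definition}

The elements of $\cK$ are uniformly bounded on $L^2(\R^n)$, and $U_t(f)^*=U_t(f^*)$. From here on, $t$ is assumed small in terms of the functions involved, independently of $h$.

\begin{prop}\label{prop:calculus}
Let $f,f'\in\Cc(G)$.
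\begin{enumerate}
\item The space $\cK$ is stable under adjoints, and under left and right multiplication by $X_a^t$.
\item For every word $\alpha$, the following hold modulo $t^{m+1}\cK$:
\[
 t^{|\alpha|}X^\alpha U_t(f)\equiv U_t(Y^\alpha*f),\qquad
 t^{|\alpha|}U_t(f)X^\alpha\equiv U_t(f*Y^\alpha).
\]
\item There are $K_{s,Y}\in\cK$, with bounds uniform in $s$ and $Y$, such that
\[
 U_t(f')U_t(f)-U_t(f'*f)=t^{m+1}\int_\fg\int_0^1f'(Y)\,U_t(sY)K_{s,Y}\,ds\,dY .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Stability under adjoints follows from Egorov's theorem. Now write \eqref{eq:dU} for $Z=Y_1,\dots,Y_d$. This is a linear system for the operators $X_a^tU_t(Y)$, with a matrix of the form $1+t^{m+1}C(Y)$. For $Y$ in a compact set and $t$ small, the matrix is invertible on $L^2$. By Beals's theorem its inverse has the same form. Hence
\[
 X^t_aU_t(Y)=Y_a^rU_t(Y)+t^{m+1}\Big(\sum_bC_{ab}(Y)\,Y_b^rU_t(Y)+C_{a0}(Y)U_t(Y)\Big).
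\]
Since $[X_a^t,\Psi_h]\subseteq\Psi_h$, integration by parts in $Y$ gives $X_a^t\cK\subseteq\cK$ and $X_a^tU_t(f)\equiv U_t(Y_a*f)$. Iterating and taking adjoints proves (a) and (b).

For (c), let $f_s$ be the left translate of $f$ by $(1-s)Y$. Then
\[
 \frac d{ds}\,U_t(sY)U_t(f_s)=U_t(sY)\big(X^t_YU_t(f_s)-U_t(Y*f_s)\big).
\]
It remains to integrate over $s\in[0,1]$ and against $f'(Y)\,dY$.
\end{proof}

\section{The limit representations}\label{sec:limits}

Fix sequences $t_\nu,h_\nu\to0$, and write $U_\nu$ for $U_{t_\nu}$ at $h=h_\nu$. A bounded sequence $(v_\nu)$ in $L^2(\R^n)$ is \emph{concentrated} if $\|(1-\Op_{h_\nu}(\theta))v_\nu\|\to0$ for every $\theta\in\Cc(\R^{2n})$ equal to $1$ near $z_0$. The operators $U_\nu(f)$ preserve this property, because $[\Op_h(\theta),U_t(f)]=O(t)$.

\begin{definition}
Choose a free ultrafilter, and equip the concentrated sequences with the limit of their inner products along it. By Proposition \ref{prop:calculus}, the formula $\varrho(f)(v_\nu)=(U_\nu(f)v_\nu)$ defines a $*$-representation of $\Cc(G)$ on the associated Hilbert space. Any such $\varrho$ is called a \emph{limit representation}.
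\end{definition}

Since $\|\varrho(f)\|\le\|f\|_{L^1}$, limit representations extend to $C^*(G)$. This section is devoted to the following theorem.

\begin{thm}\label{thm:orbit}
For every $f\in\Cc(G)$,
\[
 \sup_\varrho\|\varrho(f)\|=\sup_{\ell\in\Gamma}\|\pi_\ell(f)\|,
\]
where $\varrho$ runs over the limit representations.
\end{thm}

We often omit the index $\nu$ from $t$ and $h$.

\subsection{Wave packets}

For $z\in\R^{2n}$, let $W_z$ be the unitary dilation $\psi\mapsto h^{-n/4}\psi(\cdot/\sqrt h)$ followed by the Weyl translation by $z$. Thus
\begin{equation}\label{eq:rescale}
 W_z^*\Op_h(a)W_z=a(z+\sqrt h\,\cdot)^w .
\end{equation}
Put $d_hz=(2\pi h)^{-n}dz$ and $\langle z\rangle_h=1+|z|/\sqrt h$. For $\psi,\psi'$ in a bounded subset of the Schwartz space $\cS$, and for all $N$, we have
\begin{equation}\label{eq:packets}
 |\langle W_z\psi,W_{z'}\psi'\rangle|\le C_N\langle z-z'\rangle_h^{-N},
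 \qquad
 \int\langle v,W_z\psi\rangle W_z\psi\,d_hz=\|\psi\|^2v .
\end{equation}

Let $\fa$ be the Heisenberg algebra of real affine functions on $\R^{2n}$ under the Poisson bracket. Its Schr\"odinger representation is $\sigma(\exp A)=e^{iA^w}$. We define a linear map $A_z:\fg\to\fa$, which also depends on $t$ and $h$, by
\[
 A_z(Y)(\zeta)=h^{-1}q^t_Y(z)+h^{-1/2}\,dq^t_Y(z)\zeta .
\]
The following facts are standard in the theory of coherent states \cite{CR,Tat}.

\begin{lemma}\label{lem:packets}
Let $\psi\in\cS$, $Y\in\fg$ and $C\in\Psi_h$ range over bounded sets. The following hold uniformly in $z$, $t$ and $h$.
\begin{enumerate}
\item $W_z^*CW_z\psi$ is bounded in $\cS$. It is $O(h^\infty)$ if the symbol of $C$ vanishes on a ball of fixed radius about $z$.
\item $W_z^*X^t_YW_z\psi=iA_z(Y)^w\psi+O(t)$ in $\cS$.
\item $W_{\kappa_Yz}^*U(Y)W_z\psi$ is bounded in $\cS$.
\end{enumerate}
\end{lemma}

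\begin{proof}
Part (a) follows from \eqref{eq:rescale}. By Taylor's formula, $W_z^*X^t_YW_z=i(A_z(Y)+b_z)^w$ with $b_z$ real and
\[
 |\partial^\gamma b_z(\zeta)|\le C_\gamma\,t\,(1+|\zeta|)^{\max(2-|\gamma|,0)} .
\]
This gives (b). For (c), take $t=1$ and put $z_s=\kappa_{sY}z$ and $\psi_s=W_{z_s}^*U(sY)W_z\psi$. The derivative of $W_{z_s}$ cancels the linear part of $A_{z_s}(Y)$. After multiplying $\psi_s$ by a phase, we get $\partial_s\psi_s=ib_{z_s}^w\psi_s$. The commutator of $b_{z_s}^w$ with a monomial of degree $N$ in $x$ and $\partial_x$ has a symbol which is $O((1+|\zeta|)^N)$ together with all its derivatives. Gronwall's lemma therefore bounds $\sum_{|\beta|+|\gamma|\le N}\|x^\beta\partial^\gamma\psi_s\|^2$ for every $N$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
Every limit representation satisfies $\|\varrho(f)\|\le\sup_{\ell\in\Gamma}\|\pi_\ell(f)\|$.
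\end{prop}

\begin{proof}
Both sides are $C^*$-seminorms, so we may assume $f=f^*$. Denote the right side by $\Lambda$.

Fix a Gaussian $\psi_1$. For $a\in\Cc(\exp\fa)$ put $\psi_a=\int a(y)\sigma(y^{-1})\psi_1\,dy$. Choose $a_0$ so that $\psi_0=\psi_{a_0}$ is a unit vector, and set
\[
 \|v\|_*=\int|\langle v,W_z\psi_0\rangle|\,d_hz .
\]
By \eqref{eq:packets} and Lemma \ref{lem:packets}, $\|KW_z\psi\|_*$ is uniformly bounded for $K\in\cK$ and $\psi$ bounded in $\cS$.

For $\theta\in\Cc(\R^{2n})$, the operator $\int\theta(z)\langle\,\cdot\,,W_z\psi_0\rangle W_z\psi_0\,d_hz$ equals $\Op_h(\theta)+O(\sqrt h)$. So if $(v_\nu)$ is concentrated, the $L^2(d_hz)$ norm of $\langle v_\nu,W_z\psi_0\rangle$ tends to zero outside each neighbourhood of $z_0$. It then also tends to zero outside suitable balls shrinking to $z_0$. Fix an integer $k\ge2$. Expand $v_\nu$ by \eqref{eq:packets}, and apply Schur's test on these balls to the Hermitian kernel $\langle U_\nu(f^{*k})W_z\psi_0,W_{z'}\psi_0\rangle$. This shows that $\|\varrho(f)\|^k=\|\varrho(f^{*k})\|$ is at most the supremum of the numbers
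\[
 I_k=\limsup_\nu\|U_\nu(f^{*k})W_{z_\nu}\psi_0\|_*
\]
over all sequences $z_\nu\to z_0$. We will prove that
\begin{equation}\label{eq:growth}
 I_k\le Ck^C\Lambda^{k-1},
\end{equation}
with $C$ independent of $k$ and of the sequence. The proposition follows on taking $k$-th roots.

Pass to a subsequence along which $I_k$ is a limit. Choose linear forms $\lambda_\nu$ with $|\lambda_\nu|\le\|\cdot\|_*$, whose values at $U_\nu(f^{*k})W_{z_\nu}\psi_0$ are the norms of these vectors. On the nilpotent group $N=G\times\exp\fa$, consider the functions
\[
 b_\nu(Y,y)=\lambda_\nu\big(U_\nu(Y)W_{z_\nu}\sigma(y^{-1})\psi_1\big).
\]
Up to a phase, $W_z\sigma(y^{-1})\psi_1$ is of the form $W_{z'}\psi_1$. So Lemma \ref{lem:packets}(c) gives $|b_\nu|\le C_0$ wherever $|\delta_tY|\le1$, with $C_0$ independent of $k$. These regions exhaust $N$. Passing to a further subsequence, we may assume that $b_\nu$ converges in the sense of distributions to a function $b$ with $|b|\le C_0$. We may also assume that the graphs of $A_\nu=A_{z_\nu}$ converge to a subspace $\fk$ in the Grassmannian of $\fg\oplus\fa$. Then
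\[
 I_k=\int_N(f^{*k}\otimes a_0)\,b .
\]

We claim that the left invariant vector fields defined by $\fk$ annihilate $b$. Let $(Z,A)\in\fk$ be the limit of $(Z_\nu,A_\nu(Z_\nu))$, and take test functions $f'$ on $G$ and $a$ on $\exp\fa$. By Proposition \ref{prop:calculus}(b) and Lemma \ref{lem:packets}(b),
\[
 \big\|U_\nu(f'*Z_\nu)W_{z_\nu}\psi_a-U_\nu(f')W_{z_\nu}(iA^w\psi_a)\big\|_*\longrightarrow0 .
\]
Since $iA^w\psi_a=-\psi_{a*A}$, we obtain $\int\big((f'*Z)\otimes a+f'\otimes(a*A)\big)b=0$. This is the claim. Note also that the central element $(0,1)$ acts on $b$ by $-i$.

We may suppose $b\ne0$. Let $\fs$ be the set of $W\in\fg\oplus\fa$ whose left invariant field satisfies $Wb=i\mu(W)b$ for some real number $\mu(W)$. It is a subalgebra containing $\fk$ and $(0,1)$, and $\mu$ vanishes on $[\fs,\fs]$. With $S=\exp\fs$ and $\chi=e^{i\mu}$, we have $b(xy)=\chi(y)b(x)$ for $y\in S$.

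Let $(\ell,-e)\in\fg^*\oplus\fa^*$ be an extension of $\mu$. It annihilates $\fk$, and $e(1)=1$. The annihilator of $\fk$ is the limit of the annihilators of the graphs, so there are $e_\nu\to e$ with $e_\nu\circ A_\nu\to\ell$. After division by $e_\nu(1)$, the form $e_\nu$ is evaluation at a point $\zeta_\nu$, and these points are bounded. Therefore
\[
 \ell(Y)=\lim A_\nu(Y)(\zeta_\nu)=\lim h^{-1}q^t_Y(z_\nu+\sqrt h\,\zeta_\nu),
\]
which shows that $\ell\in\Gamma$. Regard $f$ as a measure on the subgroup $G\subset N$. By \eqref{eq:induced}, it acts with norm at most $\Lambda$ in $\Ind_S^N\chi$.

Let $F=f\otimes a_0$. Choose a compact symmetric neighbourhood $\Omega$ of the identity in $N$ containing the supports of $F$ and $f$, and write $|\cdot|$ for the invariant measures on $N$, $S$ and $N/S$. In the notation of \eqref{eq:sharp}, the Cauchy--Schwarz inequality gives
\[
 I_k\le C_0\big\|(f^{*(k-1)}*F)^\sharp\big\|_{L^1(N/S)}
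 \le C_0\,|\Omega^kS/S|^{1/2}\,\Lambda^{k-1}\,\|F^\sharp\|_{L^2(N/S)} .
\]
Moreover $\|F^\sharp\|_{L^2}^2\le\|F^\sharp\|_{L^1}\|F^\sharp\|_{L^\infty}\le\|F\|_{L^1}\|F\|_{L^\infty}|\Omega^2\cap S|$. Integration along the cosets of $S$ shows that $|\Omega^kS/S|\,|\Omega^2\cap S|\le|\Omega^{k+2}|$. The resulting bound does not involve $S$. Since $N$ has polynomial growth, \eqref{eq:growth} follows.
\end{proof}

\subsection{The lower bound}

Let $\ell\in\Gamma$ be defined by $(t_\nu,h_\nu,z_\nu)$. We abbreviate $z=z_\nu$ and $W=W_{z_\nu}$. Let
\[
 L_\nu:\fg\to(\R^{2n})^*,\qquad L_\nu Y=h^{-1/2}dq^t_Y(z),
\]
be the linear part of $A_z$. After passing to a subsequence, the graphs of $L_\nu$ converge to a subspace $\fl$. Put $J_\nu=\det(1+L_\nu^*L_\nu)^{1/2}$, so that $J_\nu\,dY$ is the Euclidean measure on the graph. Note that $J_\nu=O(h^{-n})$ and $q_a^t(z)=O(h)$.

\begin{lemma}\label{lem:bracket}
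If $(Y,v)$ and $(Y',v')$ lie in $\fl$, then $([Y,Y'],0)\in\fl$ and $\ell([Y,Y'])=\{v,v'\}$.
\end{lemma}

\begin{proof}
Approximate the two points by $(Y_\nu,L_\nu Y_\nu)$ and $(Y'_\nu,L_\nu Y'_\nu)$. By finite generation,
\[
 \{q^t_{Y_\nu},q^t_{Y'_\nu}\}=q^t_{[Y_\nu,Y'_\nu]}+t^{m+1}\textstyle\sum_ac_aq^t_a,
\]
where the bracket on the right is that of $\fg$ and the $c_a$ are bounded in $\Cb$. Evaluating at $z$ and dividing by $h$ gives the second assertion. Now differentiate at $z$ and divide by $\sqrt h$. The left side is $O(t)$, because the second derivatives of $q^t_Y$ are $O(t)$. The right side is $L_\nu Z_\nu+O(\sqrt h)$, where
\[
 Z_\nu=[Y_\nu,Y'_\nu]+t^{m+1}\textstyle\sum_ac_a(z)Y_a\longrightarrow[Y,Y'].
\]
This gives the first assertion.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $\Omega\subset\fg$ be a ball and $N>d$. For large $\nu$ and all $Y\in\Omega$,
\[
 \int_\Omega\langle\kappa^t_Y\kappa^t_{Y'}z-z\rangle_h^{-N}\,dY'\le C J_\nu^{-1}.
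\]
\end{lemma}

\begin{proof}
The field $H_{q^t_{Y'}}$ has Lipschitz constant $O(t)$, so for large $\nu$,
\begin{equation}\label{eq:displacement}
 |\kappa^t_{Y'}z-z|\ge\tfrac12|H_{q^t_{Y'}}(z)|=\tfrac12\sqrt h\,|L_\nu Y'| .
\end{equation}
When $Y=0$, the product of the integral with $J_\nu$ is thus bounded by the integral of $C(1+|\cdot|)^{-N}$ over a $d$-dimensional subspace. This proves the lemma in that case.

We reduce to $Y=0$ by a change of the variable $Y'$, which plays the part of a morphism of bisubmersions. Put $y(Y')=\kappa^t_{Y'}z$. By \eqref{eq:classical}, $q_a^t(y)=O(h)$ for bounded $Y'$. So \eqref{eq:dkappa} gives
\[
 Y_a^ry=-H_{q^t_a}(y)-t^{m+1}\textstyle\sum_bc_{ab}(Y',y)H_{q^t_b}(y)+O(h).
\]
Inverting this linear system, we find on any fixed ball of $\fg$ a vector field $\widetilde Y$ such that $\widetilde Y-Y^r=O(t)$ in $C^1$ and $\widetilde Yy=-H_{q^t_Y}(y)+O(h)$. Its time one flow $\Xi$ is injective on $\Omega$, and is $C^1$-close to the left translation by $Y$. Gronwall's lemma gives $\kappa^t_Y\kappa^t_{Y'}z=\kappa^t_{\Xi(Y')}z+O(h)$. The substitution $Y''=\Xi(Y')$ completes the proof.
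\end{proof}

\begin{prop}\label{prop:lower}
A limit representation $\varrho$ attached to $(t_\nu,h_\nu)$ satisfies $\|\pi_\ell(f)\|\le\|\varrho(f)\|$.
\end{prop}

\begin{proof}
Let $\psi\in\cS$. If $(Y_\nu,L_\nu Y_\nu)\to(Y,v)$, then Lemma \ref{lem:packets}(b) and Duhamel's formula give $W^*U_\nu(Y_\nu)W\psi\to e^{i\ell(Y)}e^{iv^w}\psi$ in $L^2$. By Lemma \ref{lem:packets}(c), \eqref{eq:packets} and \eqref{eq:displacement}, we also have $|\langle U_\nu(Y)W\psi,W\psi\rangle|\le C_N(1+|L_\nu Y|)^{-N}$ for bounded $Y$. Dominated convergence on the graphs yields
\begin{equation}\label{eq:omega}
 J_\nu\langle U_\nu(f)W\psi,W\psi\rangle\longrightarrow
 \omega_\psi(f):=\int_\fl f(Y)e^{i\ell(Y)}\langle e^{iv^w}\psi,\psi\rangle\,d(Y,v).
\end{equation}

The maps $\kappa^t_Y$ are uniformly bi-Lipschitz for bounded $Y$. So Lemmas \ref{lem:packets} and \ref{lem:volume}, with \eqref{eq:packets}, show that every $K\in\cK$ satisfies
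\[
 \|KW\psi\|^2\le CJ_\nu^{-1},\qquad|\langle U_\nu(Y)KW\psi,W\psi\rangle|\le CJ_\nu^{-1}.
\]
For $g\in\Cc(G)$ put $v_\nu(g)=J_\nu^{1/2}U_\nu(g)W\psi$. This sequence is bounded. It is concentrated by Lemma \ref{lem:packets}, as $J_\nu=O(h^{-n})$. The two bounds above and Proposition \ref{prop:calculus}(c) give
\[
 \|U_\nu(f)v_\nu(g)-v_\nu(f*g)\|\to0,\qquad\|v_\nu(g)\|^2\to\omega_\psi(g^**g).
\]
Consequently
\begin{equation}\label{eq:domination}
 \omega_\psi\big((f*g)^**(f*g)\big)\le\|\varrho(f)\|^2\,\omega_\psi(g^**g).
\end{equation}

We now let $\psi$ degenerate. By Lemma \ref{lem:bracket}, the space $\{v:(0,v)\in\fl\}$ is isotropic. So there are linear symplectic coordinates $v=(v_1,v_2)$ on $(\R^{2n})^*$ in which it meets the Lagrangian $\{v_1=0\}$ trivially. Then $\fl'=\fl\cap\{v_1=0\}$ projects injectively to $\fg$. By Lemma \ref{lem:bracket} again, its image $\fs$ is a subalgebra and $\ell([\fs,\fs])=0$. Choose Gaussians $\psi_s$ with
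\[
 \langle e^{iv^w}\psi_s,\psi_s\rangle=\exp\big(-\tfrac14(s^2|v_1|^2+s^{-2}|v_2|^2)\big).
\]
The coordinate $v_1$ is injective on a complement of $\fl'$ in $\fl$. Rescaling that complement in \eqref{eq:omega}, we find a constant $c>0$ such that
\[
 \lim_{s\to\infty}s^{\dim\fl-\dim\fl'}\omega_{\psi_s}(g)=c\int_\fs g(Y)e^{i\ell(Y)}\,dY,\qquad g\in\Cc(G).
\]
In the limit, \eqref{eq:domination} says that $f$ has norm at most $\|\varrho(f)\|$ in $\Ind_{\exp\fs}^Ge^{i\ell}$. We conclude by \eqref{eq:induced}.
\end{proof}

Propositions \ref{prop:upper} and \ref{prop:lower} prove Theorem \ref{thm:orbit}. We will apply it in the following form.

\begin{cor}\label{cor:positivity}
Let $F=(F_\alpha)_{|\alpha|=m}$ be a tuple in $\Cc(G)$. The following are equivalent.
\begin{enumerate}
\item $Q(\pi_\ell(F)v)\ge0$ for all $\ell\in\Gamma$ and all $v$.
\item $Q(\varrho(F)v)\ge0$ for all limit representations $\varrho$ and all $v$.
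\end{enumerate}
If they hold, then for every $\eps>0$ there are $\theta_1\in\Cc(\R^{2n})$ equal to $1$ near $z_0$, and $c,C>0$, such that for $t,h\le c$ and $v\in L^2(\R^n)$,
\begin{equation}\label{eq:onescale}
 Q(U_t(F)v)\ge-\eps\|v\|^2-C\|(1-\Op_h(\theta_1))v\|^2 .
\end{equation}
\end{cor}

\begin{proof}
By Theorem \ref{thm:orbit}, the two families of representations have the same joint kernel in $C^*(G)$. Each of (a) and (b) says that this kernel contains the negative part of $\sum Q_{\alpha\beta}F_\alpha^**F_\beta$.

Suppose the last assertion fails for some $\eps$. Take cutoffs $\theta_\nu$ equal to $1$ near $z_0$, with supports shrinking to $z_0$. Then there are $t_\nu,h_\nu$, as small as we like, and unit vectors $v_\nu$ with
\[
 Q(U_\nu(F)v_\nu)<-\eps-\nu\|(1-\Op_{h_\nu}(\theta_\nu))v_\nu\|^2 .
\]
The left side is bounded, so the norm on the right tends to zero. If $h_\nu$ decreases fast enough in terms of $\theta_\nu$, it follows that $(v_\nu)$ is concentrated. This contradicts (b).
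\end{proof}

\section{Summation over the scales}\label{sec:scales}

We now prove the semiclassical form of Theorem \ref{thm:melin}.

\begin{thm}\label{thm:semiclassical}
Condition (a) of Theorem \ref{thm:melin} is equivalent to the following. For every $\eps>0$ there is a neighbourhood $V_0$ of $z_0$ such that, for every $\theta\in\Cc(V_0)$ and some $C$, the operator $\Theta=\Op_h(\theta)$ satisfies
\begin{equation}\label{eq:semiclassical}
 Q(\bX\Theta w)\ge-\eps\|\bX\Theta w\|^2-C\|w\|^2,\qquad w\in L^2(\R^n),\quad0<h\le1 .
\end{equation}
\end{thm}

The proof uses a Littlewood--Paley decomposition built from the $U_t(f)$. We write $\|u\|_m=\|\bX u\|+\|u\|$ and $t_j=2^{-j}$.

\subsection{Vanishing moments}

Given an integer $m_1$, let $\cI$ be the space of compactly supported distributions on $G$ which annihilate the polynomials of weight less than $m_1$. It is a two-sided ideal for convolution, and it contains $Y^\gamma$ when $|\gamma|\ge m_1$.

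\begin{lemma}\label{lem:moments}
We can choose $m_1>mR$ so that every $f\in\cI\cap\Cc(G)$ can be written as a finite sum in both of the forms
\[
 f=\sum_{|\gamma|\ge m_1}f_\gamma*Y^\gamma,\qquad f=\sum_{|\beta|=m}g_\beta*Y^\beta,
\]
with $f_\gamma,g_\beta\in\Cc(G)$ and $\int g_\beta=0$.
\end{lemma}

\begin{proof}
A test function of integral zero is a divergence, and so has the form $\sum_{j\le p}f_j*Y_j$. Fix $g\in\Cc(G)$ with $\int g=1$. By iteration, any test function can be written as $f=g*E+\sum_{|\gamma|\ge m_1}f_\gamma*Y^\gamma$, where $E\in\cU(\fg)$ has degree less than $m_1$. If $f\in\cI$ then $g*E\in\cI$. Convolution by $g$ is unipotent on the polynomials of weight less than $m_1$. So $E\in\cI$, which forces $E=0$. This gives the first form for any $m_1$.

For the second, it suffices to show that the graded module
\[
 \mathcal M=\cU(\fg)\big/\textstyle\sum_{j\le p}\cU(\fg)\,Y_j^{m/w_j}
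\]
vanishes in large degrees. Indeed, $Y^\gamma$ is then a sum of terms $E_jY_j^{m/w_j}$ with $E_j$ of positive degree, and $\int f_\gamma*E_j=0$. We argue as for integrable modules over Kac--Moody algebras. Each generator $Y_j$ acts locally nilpotently on $\mathcal M$, since $\ad Y_j$ is locally nilpotent on $\cU(\fg)$. The set of elements of $\fg$ which act locally nilpotently is thus stable under $e^{s\ad Y_j}$. Its span is stable under $\ad Y_j$ and contains the generators, so it is $\fg$. The Poincar\'e--Birkhoff--Witt theorem, in a basis of such elements, shows that $\mathcal M$ is finite dimensional.
\end{proof}

\begin{lemma}\label{lem:LP}
Let $f\in\Cc(G)$ and $T_j=U_{t_j}(f)$, where $j$ runs over all sufficiently large integers.
\begin{enumerate}
\item If $\int f=0$, then $\|T_jT_k^*\|+\|T_j^*T_k\|\le C2^{-|j-k|}$.
\item If $f\in\cI$, then for every finite sequence with $|c_j|\le1$,
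\[
 \Big\|\sum_jc_jt_j^{-m}T_ju\Big\|\le C\|u\|_m,
 \qquad\text{and}\qquad
 \sum_jt_j^{-2m}\|T_ju\|^2\le C\|u\|_m^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=\sum f_i*Y_i$. For $s\le t$ and any test function $f'$, Proposition \ref{prop:calculus} gives
\[
 U_s(f)U_t(f')=\sum_i(s/t)^{w_i}U_s(f_i)X_i^tU_t(f')+O(s^{m+1})=O(s/t).
\]
Applying this to $(f,f^*)$ and $(f^*,f)$ proves (a). In case (b), Lemma \ref{lem:moments} gives $t^{-m}U_t(f)=\sum U_t(g_\beta)X^\beta+O(t)$. The first bound follows from (a) for the $g_\beta$ and the Cotlar--Stein lemma. Averaging its square over the signs $c_j=\pm1$ gives the second.
\end{proof}

Fix $\varphi\in\Cc(G)$ which is congruent modulo $\cI$ to the Dirac mass at the identity. Let $\varphi^\flat=(\delta_{1/2})_*\varphi-\varphi\in\cI$, where functions are pushed forward as measures. Put
\[
 \Phi_j=U_{t_j}(\varphi),\qquad\Delta_j=\Phi_{j+1}-\Phi_j=U_{t_j}(\varphi^\flat).
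\]
Since $m_1>mR$ and $\|X^t_Y\|=O(t/h)$, Taylor's formula for the exponential gives
\begin{equation}\label{eq:trivial}
 \|1-\Phi_j\|\le C(t_j/h)^{m+1}.
\end{equation}
In particular $1-\Phi_j=\sum_{k\ge j}\Delta_k$, and the series below converge absolutely for each $h$. By Lemma \ref{lem:LP}(b) and Young's inequality, summing over large $j$,
\begin{equation}\label{eq:jackson}
 \sum_jt_j^{-2m}\|(1-\Phi_j)u\|^2\le C\|u\|_m^2 .
\end{equation}
The same lemma, applied to $Y^\beta*\varphi^\flat$, gives $\|X^\beta\Delta_ku\|\le Ct_k^{m-|\beta|}\|u\|_m$. Also $\|X^\beta\Phi_j\|\le Ct_j^{-|\beta|}$. Hence
\begin{equation}\label{eq:interpolation}
 \|X^\beta u\|\le C\big(t^{m-|\beta|}\|u\|_m+t^{-|\beta|}\|u\|\big),\qquad|\beta|<m,\quad0<t\le1 .
\end{equation}

\subsection{A slowly varying partition of the scales}

Choose a real $\eta\in\Cc((-1,1))$ with $\sum_{b\in\mathbb Z}\eta(x-b)^2=1$. For large integers $L$ and $b_0$, put $j_0=b_0L$ and
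\[
 \eta_b(j)=\eta(j/L-b),\qquad S_b=\sum_{j\ge j_0}\eta_b(j)\Delta_j\quad(b\ge b_0).
\]

\begin{lemma}\label{lem:IMS}
There is a constant $C$, independent of $L$ and $b_0$, such that $\sum_{b>b_0}\|\bX S_bu\|^2\le C\|u\|_m^2$ and
\[
 \Big|Q(\bX u)-\sum_{b>b_0}Q(\bX S_bu)\Big|\le\frac CL\|u\|_m^2+C_{L,b_0}\|u\|\,\|u\|_m .
\]
\end{lemma}

\begin{proof}
We have
\[
 \sum_{b\ge b_0}S_b^*S_b-(1-\Phi_{j_0})^*(1-\Phi_{j_0})=\sum_{j,k\ge j_0}c_{jk}\Delta_j^*\Delta_k,
\]
where $c_{jk}=-\frac12\sum_b(\eta_b(j)-\eta_b(k))^2=O(|j-k|^2/L^2)$. Fix $i$, and put $E_j=\Delta_j^*\Delta_{j+i}$. By Lemma \ref{lem:LP}(a),
\[
 \|E_jE_{j'}^*\|+\|E_j^*E_{j'}\|\le C\min(2^{-2|i|},2^{-|j-j'|})\le C2^{-|i|}2^{-|j-j'|/2}.
\]
By the Cotlar--Stein lemma, the terms with $k=j+i$ add up to an operator of norm $O(i^22^{-|i|/2}L^{-2})$. The whole sum is thus $O(L^{-2})$. In particular $\sum_b\|S_b\bX u\|^2\le C\|u\|_m^2$. By Proposition \ref{prop:calculus}, $\Phi_{j_0}\bX$ and $S_{b_0}\bX$ are bounded uniformly in $h$. So the lemma holds with $S_b\bX$ in place of $\bX S_b$.

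It remains to show that
\begin{equation}\label{eq:commutator}
 \sum_{b>b_0}\|[\bX,S_b]u\|^2\le CL^{-2}\|u\|_m^2 .
\end{equation}
For $b>b_0$, summation by parts gives $S_b=\sum_j(\eta_b(j-1)-\eta_b(j))\Phi_j$. So any finite sum $\sum_b\pm S_b$ has the form $\sum_jc_j\Phi_j$ with $|c_j|\le C/L$. For $|\alpha|=m$ we have
\[
 [X^\alpha,\Phi_j]=t_j^{-m}U_{t_j}(Y^\alpha*\varphi-\varphi*Y^\alpha)+O(t_j),
\]
and $Y^\alpha*\varphi-\varphi*Y^\alpha\in\cI$. Lemma \ref{lem:LP}(b) gives $\|\sum_b\pm[\bX,S_b]u\|\le CL^{-1}\|u\|_m$. Averaging over the signs proves \eqref{eq:commutator}.
\end{proof}

For $b>b_0$ we have $S_b=U_{\tau_b}(f_L)$, where
\[
 \tau_b=t_{bL},\qquad f_L=\sum_{|i|<L}\eta(i/L)\,(\delta_{2^{-i}})_*\varphi^\flat\in\cI .
\]
The function $f_L$ does not depend on $b$, so each $S_b$ lives at a single scale. Before applying \eqref{eq:onescale}, we remove from $u$ the scales much larger than $\tau_b$. This makes the errors summable. Given a further integer $k\ge1$, put
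\[
 F=\bY*f_L,\qquad u_b=\tau_b^{-m}(1-\Phi_{bL-k})u .
\]

\begin{lemma}\label{lem:pieces}
If $b_0$ is large enough in terms of $L$ and $k$, then
\begin{align*}
 \sum_{b>b_0}\|u_b\|^2&\le C4^{km}\|u\|_m^2,\\
 \sum_{b>b_0}\|\bX S_bu-U_{\tau_b}(F)u_b\|^2&\le C_L\big(4^{-k}\|u\|_m^2+\|u\|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:jackson}. For the second, write $\tau=\tau_b$ and $s=2^k\tau$. Proposition \ref{prop:calculus}(b) gives
\[
 \bX S_bu-U_\tau(F)u_b=\tau^{-m}U_\tau(F)U_s(\varphi)u+O(\tau\|u\|).
\]
By Lemma \ref{lem:moments}, $F=\sum F_\gamma*Y^\gamma$ with $|\gamma|\ge m_1>m$. Two more applications of Proposition \ref{prop:calculus}(b) give
\[
 \tau^{-m}U_\tau(F)U_s(\varphi)=\sum_\gamma2^{-k(|\gamma|-m)}\,U_\tau(F_\gamma)\,s^{-m}U_s(Y^\gamma*\varphi)+O(\tau),
\]
with constants depending only on $L$. Since $Y^\gamma*\varphi\in\cI$, we conclude by Lemma \ref{lem:LP}(b).
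\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semiclassical}]
Assume condition (a) of Theorem \ref{thm:melin}. Since $\pi_\ell(f_L)v$ is always a smooth vector, Corollary \ref{cor:positivity} applies to $F$. Given $\eps'>0$, take $\theta_1$ and $c$ as in \eqref{eq:onescale}, with $\eps'$ in place of $\eps$. Put $\Theta_1=\Op_h(\theta_1)$, and let $V_0$ be the interior of $\{\theta_1=1\}$. Let $\theta\in\Cc(V_0)$ and $u=\Theta w$. We may assume $h\le c$, since otherwise $\bX$ is uniformly bounded.

Take $b_0$ so large that Lemma \ref{lem:pieces} applies, that $\tau_{b_0}\le c$, and that the sets $\kappa^t_Y(\supp\theta)$, for $t\le2^k\tau_{b_0}$ and $Y\in\supp\varphi$, stay in a compact subset of $V_0$. Egorov's theorem and \eqref{eq:trivial} then give, for every $N$,
\[
 \|(1-\Theta_1)u_b\|\le C_N\min\big(\tau_b^{-m}h^N,\ \tau_bh^{-m-1}\big)\|w\| .
\]
We use the first bound when $\tau_b\ge h^{m+1}$ and the second otherwise. This shows that $\sum_b\|(1-\Theta_1)u_b\|^2\le C'\|w\|^2$. Now apply \eqref{eq:onescale} to each $u_b$, and sum with the help of Lemmas \ref{lem:IMS} and \ref{lem:pieces}. We obtain
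\[
 Q(\bX u)\ge-\Big(\frac CL+C_L2^{-k}+C4^{km}\eps'\Big)\|u\|_m^2-C'\|w\|\,\|u\|_m-C'\|w\|^2 .
\]
Here $C$ is independent of our choices, $C_L$ depends only on $L$, and $C'$ may depend on all of them. Choosing first $L$, then $k$, then $\eps'$, we make the bracket as small as we wish. This proves \eqref{eq:semiclassical}.

Conversely, assume \eqref{eq:semiclassical}, and take $\theta=1$ near $z_0$. Let $f\in\Cc(G)$ and let $(v_\nu)$ be concentrated. Put $w=t^mU_\nu(f)v_\nu$. Since $[X^\alpha,\Theta]\in\sum_{|\beta|<|\alpha|}\Psi_hX^\beta$, Proposition \ref{prop:calculus} gives
\[
 \bX\Theta w=U_\nu(\bY*f)v_\nu+o(1),\qquad w=o(1).
\]
As $\eps$ is arbitrary, $Q(\varrho(\bY*f)v)\ge0$ in every limit representation. By Corollary \ref{cor:positivity}, $Q(\pi_\ell(\bY)\pi_\ell(f)v)\ge0$ for all $\ell\in\Gamma$. Finally, let $f$ run through an approximate identity.
\end{proof}

The bracket condition enters only through the next lemma.

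\begin{lemma}\label{lem:gain}
Suppose that some $Z$ of weight $r$ has $q_Z\ne0$ on $\supp\theta$. Then
\[
 \|X^\beta\Theta w\|\le Ch^{(m-|\beta|)/r}\big(\|\Theta w\|_m+\|w\|\big),\qquad|\beta|\le m .
\]
\end{lemma}

\begin{proof}
We may assume $h$ is small. By ellipticity, $\Theta=hX_ZE\Theta+O(h^\infty)$ for some $E\in\Psi_h$. So $\|\Phi_j\Theta w\|\le Cht_j^{-r}\|\Theta w\|+O(h^\infty)\|w\|$. Choose $t_j$ comparable to $h^{1/r}$ with $Cht_j^{-r}\le\frac12$. Then \eqref{eq:jackson} gives the result for the empty word. The other cases follow from \eqref{eq:interpolation} with $t=h^{1/r}$.
\end{proof}

\section{Estimates on the manifold}\label{sec:proofs}

In this section $X_j$ again denotes the operator on $M$, and $X_{j,h}$ its semiclassical model. For $B\in\Psi^0(M)$ with wave front set close to the ray through $\rho_0$, and $u\in C^\infty(M)$, we put
\[
 v=Bu,\qquad N_k=\|u\|+\sum_{|\alpha|\le k}\|X^\alpha v\|\quad(k\ge-1).
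\]
Constants may depend on $B$ unless we say otherwise. Modulo a smoothing operator, $B$ has its kernel supported in our chart, so we can work in $\R^n$.

\subsection{Decomposition into frequencies}

We first assume that the full Weyl symbol of $X_j$ equals $iq_j$ for large $|\xi|$ in a conic neighbourhood of $\rho_0$. This assumption is removed after Lemma \ref{lem:lower-order}.

Let $V_0$ be a neighbourhood of $z_0=(x_0,\xi_0)$ on which $\tilde q_j=q_j$. Choose a real radial $\chi\in\Cc(\R^n\setminus0)$ with $\int_0^\infty\chi(h\xi)^2\,dh/h=1$, and put $\chi_h=\chi(hD_x)$. Then $\int_0^1\chi_h^2\,dh/h$ is the identity modulo a smoothing operator. We take $\chi$ supported in a thin shell about $|\xi|=|\xi_0|$, and $\WF(B)$ in a narrow cone, so that
\[
 \{(x,\xi)\in\WF(B):\xi\in\supp\chi\}
\]
is a compact subset of $V_0$. Choose $\theta\in\Cc(V_0)$ equal to $1$ near this set, and put $v_h=\Theta\chi_hv$.

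\begin{lemma}\label{lem:frequencies}
For every word $\alpha$ and every $s\ge0$,
\[
 \Big(\int_0^1h^{-2s}\|\chi_hX^\alpha v-X_h^\alpha v_h\|^2\,\frac{dh}h\Big)^{1/2}
 \le C\Big(\|u\|+\sum_{|\gamma|<|\alpha|}\|X^\gamma v\|_{H^s}\Big).
\]
\end{lemma}

\begin{proof}
By homogeneity, $iq_j(x,\xi)=\frac ihq_j(x,h\xi)$. So the symbolic calculus gives $X^\alpha\chi_hB=X_h^\alpha\Theta\chi_hB+O(h^\infty)$ in operator norm. Next, $\chi_hX^\alpha-X^\alpha\chi_h$ is a sum of terms $C_{\gamma,h}X^\gamma$ with $|\gamma|<|\alpha|$, where $C_{\gamma,h}$ is an iterated commutator of $\chi_h$ with the $X_j$. The family $(\chi_h)$ is a single pseudodifferential operator of order zero, with symbol valued in $L^2((0,1],dh/h)$. The same is then true of $(C_{\gamma,h})$. With the weight $h^{-s}$, these operators have order $s$. Their Sobolev continuity gives the result.
\end{proof}

\begin{lemma}\label{lem:lower-order}
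There is a conic neighbourhood of $\rho_0$ such that, if it contains $\WF(B)$, then
\begin{equation}\label{eq:lower-order}
 N_{m-1}\le C\big(tN_m+t^{-m}\|u\|\big),\qquad0<t\le1 .
\end{equation}
Under the bracket condition of order $r$, we also have
\begin{equation}\label{eq:subelliptic}
 \sum_{|\alpha|\le m}\|X^\alpha v\|_{H^{(m-|\alpha|)/r}}\le CN_m .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:frequencies}, $\int_0^1\|v_h\|_m^2\,dh/h\le CN_m^2$. Apply \eqref{eq:interpolation} to $v_h$ and integrate. Using Lemma \ref{lem:frequencies} again, we get $N_k\le C(tN_m+t^{-m}\|u\|+N_{k-1})$ for $k<m$. Induction on $k$ gives \eqref{eq:lower-order}. For \eqref{eq:subelliptic}, use Lemma \ref{lem:gain} and Lemma \ref{lem:frequencies} with $s=(m-|\alpha|)/r$, and argue by induction on $|\alpha|$.
\end{proof}

In general, our assumption on the Weyl symbols can be arranged by adding operators of order zero to the $X_j$. This changes $X^\alpha$ by an element of $\sum_{|\gamma|<|\alpha|}\Psi^0X^\gamma$. The norms in Lemma \ref{lem:lower-order} are replaced by equivalent ones, so that lemma holds for the original operators. In particular, for every $\eps>0$,
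\begin{equation}\label{eq:absorb}
 N_{m-1}\le\eps\|\bX v\|+C_\eps\|u\| .
\end{equation}
The quantities $Q(\bX v)$ and $\|\bX v\|^2$ change by $O(N_mN_{m-1})$. By \eqref{eq:absorb}, this does not affect condition (b) of Theorem \ref{thm:melin}. We may therefore keep the assumption in the following proof.

\begin{proof}[Proof of Theorem \ref{thm:melin}]
Assume (a). Given $\eps$, take $V_0$ as in Theorem \ref{thm:semiclassical}, and then $\chi$, $B$ and $\theta$ as above. By Lemma \ref{lem:frequencies},
\[
 Q(\bX v)=\int_0^1Q(\bX_hv_h)\,\frac{dh}h+O(N_mN_{m-1}),
\]
and likewise for $\|\bX v\|^2$. Apply \eqref{eq:semiclassical} to $w=\chi_hv$ and integrate. This gives
\[
 Q(\bX v)\ge-\eps\|\bX v\|^2-CN_mN_{m-1}.
\]
By \eqref{eq:absorb}, condition (b) follows with $2\eps$ in place of $\eps$.

Conversely, assume (b), and take $B$ microlocally equal to $1$ near $\rho_0$. Let $\theta$ be supported close to $z_0$, and let $u$ be $\Theta w$ multiplied by a cutoff in the chart equal to $1$ near the projection of $\supp\theta$. Then $\bX Bu=\bX_h\Theta w+O(h^\infty)\|w\|$. So \eqref{eq:semiclassical} holds, and Theorem \ref{thm:semiclassical} gives (a).
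\end{proof}

\subsection{Maximal estimates}

Let $a$ be the constant matrix with columns $a_\alpha(\rho_0)$, $|\alpha|=m$, so that $P_{\rho_0}=a\bY$. For any $\eps>0$, the operator $A_\alpha-a_\alpha(\rho_0)$ is the sum of an operator of norm at most $\eps$, one of order $-1$, and one which is smoothing near $\rho_0$. So if $\WF(B)$ lies in a small enough conic neighbourhood, depending on $\eps$, then \eqref{eq:absorb} gives
\begin{equation}\label{eq:freeze}
 \|Pv-a\bX v\|\le\eps\|\bX v\|+C\|u\| .
\end{equation}
We also note that, for any scalar operator $J$ of order $s$,
\begin{equation}\label{eq:PJ}
 [P,J]=\sum_{|\beta|<m}J_\beta X^\beta,
\end{equation}
where the $J_\beta$ have order $s$, depend continuously on $J$, and satisfy $\WF(J_\beta)\subseteq\WF(J)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is clear that (b) implies (c). Assume (c), and fix a microlocal inverse of the elliptic operator which appears there. For every $B$ with $\WF(B)$ close to $\rho_0$, we get $\|\bX v\|\le C_1\|Pv\|+CN_{m-1}$, with $C_1$ independent of $B$. By \eqref{eq:absorb} and \eqref{eq:freeze}, on a smaller cone we have $\|\bX v\|\le2C_1\|a\bX v\|+C\|u\|$. Theorem \ref{thm:melin}, for the form $Q(w)=8C_1^2\|aw\|^2-\|w\|^2$, gives
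\[
 \|\pi_\ell(\bY)w\|^2\le8C_1^2\|\pi_\ell(P_{\rho_0})w\|^2
\]
for all $\ell\in\Gamma$ and all smooth vectors $w$. As $\pi_\ell(\bY)$ is injective for $\ell\ne0$, this proves (a).

Now assume (a). By Remark \ref{rmk:columns}, there is $C_1$ such that the form $Q(w)=C_1\|aw\|^2-\|w\|^2$ satisfies condition (a) of Theorem \ref{thm:melin}. Taking $\eps=\frac12$ in that theorem, we get $\|\bX v\|^2\le2C_1\|a\bX v\|^2+C\|u\|^2$. Together with \eqref{eq:absorb} and \eqref{eq:freeze}, this gives
\begin{equation}\label{eq:localized}
 \sum_{|\alpha|\le m}\|X^\alpha Bu\|\le C\big(\|PBu\|+\|u\|\big)
\end{equation}
whenever $\WF(B)$ is close enough to $\rho_0$. Fix one such $B$, satisfying Lemma \ref{lem:lower-order} and microlocally equal to $1$ on an open conic neighbourhood $V$ of $\rho_0$.

It remains to remove $B$ from the right side. Choose cutoffs $B_0,B_1,\ldots\in\Psi^0(M)$, with wave front sets in a fixed closed subcone of $V$, such that $B_0=1$ near $\rho_0$ and $B_{i+1}=1$ near $\WF(B_i)$. We can arrange that each symbol seminorm of $B_i$ grows at most geometrically in $i$. Put
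\[
 n_i=\|u\|+\sum_{|\alpha|\le m}\|X^\alpha B_iu\|,\qquad n_i'=\|u\|+\sum_{|\alpha|<m}\|X^\alpha B_iu\| .
\]
Apply \eqref{eq:localized} and \eqref{eq:lower-order} to the functions $B_iu$, and use \eqref{eq:PJ} with $J=B_i$. Only finitely many seminorms are involved in the remainders. So there is $A\ge2$ such that, for $0<t\le1$,
\[
 n_i\le A^{i+1}(\|Pu\|+n'_{i+1}),\qquad
 n'_{i+1}\le A^{i+1}(t\,n_{i+1}+t^{-m}\|u\|),
\]
and $n_i\le A^{i+1}\|u\|_{H^m}$. Take $c=A^{-2m-3}$ and $t=cA^{-2i-2}$. Then
\[
 n_i\le c\,n_{i+1}+c^{-m}A^{(2m+2)(i+1)}\big(\|Pu\|+\|u\|\big).
\]
Multiplying by $c^i$ and summing gives $n_0\le C(\|Pu\|+\|u\|)$. Hence (b) holds for any operator which is elliptic at $\rho_0$ and has its wave front set in the region where $B_0=1$.
\end{proof}

\subsection{Regularity}

\begin{proof}[Proof of Corollary \ref{cor:regularity}]
Take $B$ and $V$ as in the preceding proof. By \eqref{eq:localized} and \eqref{eq:subelliptic},
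\begin{equation}\label{eq:final}
 \sum_{|\alpha|\le m}\|X^\alpha Bw\|_{H^{(m-|\alpha|)/r}}\le C\big(\|PBw\|+\|w\|\big),\qquad w\in C^\infty(M).
\end{equation}
Let $Pu$ be in $H^s$ at $\rho\in V$. Suppose that, for some $s'\le s$, all the $X^\beta u$ with $|\beta|<m$ are in $H^{s'}$ at $\rho$. This is true when $s'$ is sufficiently negative.

Choose $J$ of order $s'$, elliptic at $\rho$ and microlocally supported close to $\rho$. Approximate it by smoothing operators $J_\eps$ whose symbols are bounded in $S^{s'}_{1,0}$ and have the same microlocal support. By \eqref{eq:PJ}, the right side of \eqref{eq:final} stays bounded for $w=J_\eps u$. Hence $X^\alpha Ju\in H^{(m-|\alpha|)/r}$ for $|\alpha|\le m$. Commuting $J$ with $X^\alpha$, we find by induction on $|\alpha|$ that $X^\alpha u$ is in $H^{s'+(m-|\alpha|)/r}$ at $\rho$.

We may therefore replace $s'$ by $\min(s,s'+1/r)$. After finitely many steps we reach $s'=s$, and one more step gives the assertion. Since $V$ does not depend on $s$, the statement about wave front sets follows.
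\end{proof}

\begin{thebibliography}{AMY22}

\bibitem[AMY21]{AMY21} I.~Androulidakis, O.~Mohsen and R.~Yuncken, \emph{The convolution algebra of Schwartz kernels along a singular foliation}, J. Operator Theory 85 (2021), 475--503.

\bibitem[AMY22]{AMY22} I.~Androulidakis, O.~Mohsen and R.~Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

\bibitem[AS09]{AS09} I.~Androulidakis and G.~Skandalis, \emph{The holonomy groupoid of a singular foliation}, J. Reine Angew. Math. 626 (2009), 1--37.

\bibitem[AS11]{AS11} I.~Androulidakis and G.~Skandalis, \emph{Pseudodifferential calculus on a singular foliation}, J. Noncommut. Geom. 5 (2011), 125--152.

\bibitem[BCN82]{BCN} P.~Bolley, J.~Camus and J.~Nourrigat, \emph{La condition de H\"ormander--Kohn pour les op\'erateurs pseudo-diff\'erentiels}, Comm. Partial Differential Equations 7 (1982), 197--221.

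\bibitem[CF78]{CF} A.~C\'ordoba and C.~Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978), 979--1005.

\bibitem[CGG87]{CGG} L.~Corwin, F.~P.~Greenleaf and G.~Gr\'elaud, \emph{Direct integral decompositions and multiplicities for induced representations of nilpotent Lie groups}, Trans. Amer. Math. Soc. 304 (1987), 549--583.

\bibitem[CR97]{CR} M.~Combescure and D.~Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997), 377--404.

\bibitem[Deb25]{Deb} C.~Debord, \emph{Hypoellipticit\'e de polyn\^omes de champs de vecteurs et conjectures de Helffer et Nourrigat}, S\'eminaire Bourbaki, arXiv:2504.13508.

\bibitem[DS14]{DS} C.~Debord and G.~Skandalis, \emph{Adiabatic groupoid, crossed product by $\R_+^*$ and pseudodifferential calculus}, Adv. Math. 257 (2014), 66--91.

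\bibitem[FR16]{FR} V.~Fischer and M.~Ruzhansky, \emph{Quantization on nilpotent Lie groups}, Progress in Mathematics 314, Birkh\"auser, 2016.

\bibitem[Heb98]{Heb} W.~Hebisch, \emph{On operators satisfying the Rockland condition}, Studia Math. 131 (1998), 63--71.

\bibitem[HN79]{HN79} B.~Helffer and J.~Nourrigat, \emph{Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e}, Comm. Partial Differential Equations 4 (1979), 899--958.

\bibitem[HN85]{HN85} B.~Helffer and J.~Nourrigat, \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}, Progress in Mathematics 58, Birkh\"auser, 1985.

\bibitem[H\"or67]{Hor67} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem[H\"or85]{Hor85} L.~H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

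\bibitem[Hul72]{Hul} A.~Hulanicki, \emph{On the spectrum of convolution operators on groups with polynomial growth}, Invent. Math. 17 (1972), 135--142.

\bibitem[Mel71]{Mel} A.~Melin, \emph{Lower bounds for pseudo-differential operators}, Ark. Mat. 9 (1971), 117--140.

\bibitem[Moh21]{Moh21} O.~Mohsen, \emph{Blow-up groupoid of singular foliations}, arXiv:2105.05201.

\bibitem[Moh26a]{Moh26a} O.~Mohsen, \emph{Abstract maximal hypoellipticity and applications}, arXiv:2601.13741.

\bibitem[Moh26b]{Moh26b} O.~Mohsen, \emph{Microlocal maximal hypoellipticity from the geometric viewpoint: I}, arXiv:2601.22122.

\bibitem[Nou86]{Nou86} J.~Nourrigat, \emph{R\'eduction microlocale des syst\`emes d'op\'erateurs pseudo-diff\'erentiels}, Ann. Inst. Fourier 36 (1986), no.~3, 83--108.

\bibitem[Nou87]{Nou87} J.~Nourrigat, \emph{In\'egalit\'es $L^2$ et repr\'esentations de groupes nilpotents}, J. Funct. Anal. 74 (1987), 300--327.

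\bibitem[Nou90]{Nou90} J.~Nourrigat, \emph{Subelliptic systems}, Comm. Partial Differential Equations 15 (1990), 341--405.

\bibitem[Nou91]{Nou91} J.~Nourrigat, \emph{Syst\`emes sous-elliptiques II}, Invent. Math. 104 (1991), 377--400.

\bibitem[RS76]{RS} L.~P.~Rothschild and E.~M.~Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976), 247--320.

\bibitem[Tat04]{Tat} D.~Tataru, \emph{Phase space transforms and microlocal analysis}, in Phase space analysis of partial differential equations II, Scuola Norm. Sup., Pisa, 2004, 505--524.

\bibitem[vEY19]{vEY} E.~van Erp and R.~Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. 756 (2019), 151--182.

\bibitem[Zwo12]{Zwo} M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
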